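\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\T}{\mathbb T}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Two-dimensional blow-up for the inviscid primitive equations]{Burgers profile and stable two-dimensional blow-up for the inviscid primitive equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Horizontally odd solutions of the two-dimensional inviscid primitive equations can blow up on their symmetry axis. Collot, Ibrahim and Qian recently proved analytic bounds in a strip of width $\rho(T-t)^{3/2}$, with $\rho$ small, for data whose trace on the axis is close to a self-similar profile. We treat all odd analytic data with a nondegenerate maximal compression at a wall, identify the two-dimensional profile, and compute the optimal $\rho$ in terms of an explicit functional $\kappa$ of the data. If $\kappa>0$, the solution extends up to time $T$ on a strip of fixed width and forms a cube-root cusp.

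We then construct an open set of odd periodic data for which this is the first and only singularity of the full solution. For another open set, on which $\kappa<0$, the solution breaks down earlier, off the axis. The last result follows from a breakdown criterion that needs no symmetry.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The inviscid primitive equations}

An ideal fluid in a thin channel is described to leading order by the inviscid primitive, or hydrostatic Euler, equations
\begin{equation}\label{PE}
u_t+uu_X+wu_Z+p_X=0,\qquad p_Z=0,\qquad u_X+w_Z=0,\qquad w|_{Z=0,1}=0,
\end{equation}
where $0\le Z\le1$. We normalize the flux by $\int_0^1u\,dZ=0$, so that one can take $p=-\int_0^1u^2\,dZ$. The Cauchy problem is ill-posed in Sobolev spaces \cite{Ren,HN}. It is locally well-posed for convex velocity profiles \cite{Bre,MW} and for analytic data \cite{KTVZ}. By an \emph{analytic solution} we mean a $C^1$ solution that is real-analytic in $(X,Z)$ up to the walls, locally uniformly in time.

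Finite-time blow-up was proved by Cao, Ibrahim, Nakanishi and Titi \cite{CINT} for certain odd data, and by Wong \cite{Wong} for certain data that are constant on a vertical line. For a class of convex data, Ca\~nulef-Aguilar \cite{Can} showed that either regularity or convexity is lost. These arguments neither locate nor describe the first singularity.

\subsection{Singularity formation on the symmetry axis}

If $u$ is odd in $X$, the trace $a=-u_X|_{X=0}$ solves the Proudman--Johnson equation, which has an explicit Lagrangian solution formula \cite{CISY,SS}. Collot, Ibrahim and Lin \cite{CIL} found an open set of traces that blow up at a time $T$ like $\tau^{-1}e^{-|\log\tau|Z}=\tau^{Z-1}$. Here and below
\[
\tau=T-t .
\]
Our starting point is the work of Collot, Ibrahim and Qian \cite{CIQ}. For traces in this open set, they refine the expansion of $a$ and show that $\tau^4u_{XXX}(t,0,0)$ has a limit $f_\infty$. Their main two-dimensional result gives
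\begin{equation}\label{bound}
|\partial_X^{2i+1}u(t,0,Z)|\le M\rho^{-2i-1}(2i+1)!\,\tau^{-3i-1}\qquad(i\ge0,\ 0\le Z\le1)
\end{equation}
for some small $\rho>0$, and hence a solution in the shrinking strip $|X|<\rho\tau^{3/2}$. This leaves open the profile in that strip, the behavior outside it, and whether the solution in the whole channel lives until time $T$. It is suggested in \cite{CIQ} that the last point may depend on the sign of $f_\infty$.

\subsection{The two-dimensional profile and the optimal analytic bound}

Let $u_0$ be real-analytic near $\{0\}\times[0,1]$, odd in $X$, and of zero vertical mean. Set $a_0=-\partial_Xu_0(0,\cdot)$, $b_0=\partial_X^3u_0(0,\cdot)$ and
\[
A(Z)=a_0(0)-a_0(Z),\qquad B(Z)=\tfrac16\bigl(b_0(0)-b_0(Z)\bigr).
\]
We call $u_0$ \emph{admissible} if $A'(0)>0$ and $A>0$ on $(0,1]$. For such data we define
\begin{equation}\label{Tkappa}
S(\sigma)=\int_0^1\frac{dZ}{\sigma+A(Z)},\qquad T=\int_0^\infty S^2\,d\sigma,\qquad
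\kappa=4\int_0^\infty S^3\int_0^1\frac{B(Z)\,dZ}{(\sigma+A(Z))^2}\,d\sigma .
\end{equation}
The integrals converge because $|B|\lesssim A$ and $S\lesssim\log(1+1/\sigma)$. The formula for $T$ is that of \cite{CISY,SS}. Let $\Psi$ be the self-similar Burgers profile (see \cite{CGM1}), and let $x_*$ be the radius of convergence of its Taylor series:
\[
\Psi+\kappa\Psi^3=-x,\qquad\Psi(0)=0,\qquad x_*=\frac{2}{3\sqrt{3|\kappa|}}\in(0,\infty].
\]

\begin{theorem}\label{th:profile}
Let $u_0$ be admissible. Then \eqref{PE} has a unique analytic solution with datum $u_0$ near $[0,T)\times\{0\}\times[0,1]$, and the following hold.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.3em]
\item \emph{Profile.} Let $r<x_*$. For $t$ close to $T$ and every $Z\in[0,1]$, the function $u(t,\cdot,Z)$ extends holomorphically to $|X|<r\tau^{3/2}$. Uniformly on this disc and in $Z$,
\begin{equation}\label{profile}
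u(t,X,Z)=\tau^{1/2}\,\Psi\Bigl(\frac{X}{\tau^{3/2}}\Bigr)\Bigl[\tau^Z+O\Bigl(\frac{\log|\log\tau|}{|\log\tau|}\Bigr)\Bigr].
\end{equation}
In particular $f_\infty=6\kappa$.
\item \emph{Optimal constant.} If $\rho<x_*$, then \eqref{bound} holds for some $M$ and all $t$ close to $T$. If $\rho>x_*$, it does not.
\end{enumerate}
\end{theorem}

\begin{remark}
(i) No closeness to a profile is assumed. If $a_0$ attains its maximum in the interior, or at a wall with zero slope, then the corresponding function $S$ is at least $c\sigma^{-1/2}$ near $0$ and the trace is global. Thus, up to the reflection $Z\mapsto1-Z$, the only blowing-up traces we omit are those that attain their maximum at both walls.

(ii) The error in \eqref{profile} has the size of the first correction found on the axis in \cite{CIQ}. We do not revisit the subleading profiles or the vertical derivative bounds of that paper.

(iii) Part (ii) concerns bounds that are uniform in time. We do not claim that, at a fixed time, the Taylor series diverges beyond $x_*\tau^{3/2}$.
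\end{remark}

\subsection{Extension to a fixed strip and formation of a cusp}

For $\kappa>0$ and $\tau\ge0$, let $G(\tau,X)$ be the real root of $\tau G+\kappa G^3=-X$. It equals $\tau^{1/2}\Psi(X/\tau^{3/2})$ when $\tau>0$.

\begin{theorem}\label{th:cusp}
Let $u_0$ be admissible with $\kappa>0$. There are $t_1<T$ and $X_1>0$ such that $u$ extends as an analytic solution to all $t_1\le t\le T$, $|X|\le X_1$, $0\le Z\le1$ with $(t,X)\ne(T,0)$. On this set, with $\varrho=\tau+|X|^{2/3}$,
\begin{equation}\label{cusp}
u(t,X,Z)=G(\tau,X)\Bigl[\varrho^Z+O\Bigl(\frac{\log|\log\varrho|}{|\log\varrho|}\Bigr)\Bigr],\qquad |u_X|\lesssim\frac1\varrho .
\end{equation}
Consequently $u$ stays bounded in $C^{1/3}_X$, uniformly in $Z$, and $u(T,X,0)\sim-(X/\kappa)^{1/3}$ as $X\to0$.
\end{theorem}

For example, an admissible datum $-a_0(Z)\sin X$ has $B=A/6$, hence $\kappa>0$.

\subsection{Stable blow-up in the periodic channel}

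The two theorems above are local in $X$. We now work on $\T=\mathbb R/2\pi\mathbb Z$, with data of the form
\begin{equation}\label{data}
u_0=g(X)\phi_k(Z)+\tilde u_0(X,Z),\qquad \phi_k(Z)=e^{-kZ}-\frac{1-e^{-k}}k,\qquad k\ge1.
\end{equation}
Fix $r_1>0$, and let $\|\cdot\|_{r_1}$ be the supremum norm of holomorphic functions on the set where $|\Im X|<r_1$ and $\operatorname{dist}(Z,[0,1])<r_1$.

\begin{theorem}\label{th:global}
Let $g$ be odd and real-analytic on $\T$, with $g'(0)=-1<g'(X)$ for $X\neq0$ and $g'''(0)>0$; for instance $g=-\sin$. There is $\mu_0>0$ with the following property. Let $\tilde u_0$ be real, periodic, odd in $X$ and of zero vertical mean, and assume
\[
\mu:=k^{-1}+\|\tilde u_0\|_{r_1}\le\mu_0 .
\]
Then \eqref{data} is admissible, $\kappa>0$, and the periodic analytic solution has lifespan exactly $T$. It is analytic up to and including time $T$ at every point with $X\ne0$, and it satisfies \eqref{profile} and \eqref{cusp}.
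\end{theorem}

To our knowledge, this is the first description of the first singularity of a periodic solution of \eqref{PE}. For the inviscid Prandtl system, where the pressure is prescribed, such a description was given in \cite{CGM2}.

\subsection{Breakdown away from the axis}

The requirement that $g'$ be minimal at the origin cannot be dropped. This follows from our last result, which assumes neither symmetry nor analyticity.

\begin{theorem}\label{th:break}
Let $g\in C^1(\T)$ and $t_*>0$ satisfy $1+t_*\min g'<0$. If $k^{-1}+\|\tilde u_0\|_{L^\infty}$ is small enough, then \eqref{PE} has no solution $(u,w,p)\in C^1([0,t_*]\times\T\times[0,1])$ with datum \eqref{data}.
\end{theorem}

\begin{remark}\label{rk:sign}
Let $g$ be odd and analytic with $g'(0)=-1$, and let $\tilde u_0$ be as in Theorem \ref{th:global}. Lemma \ref{lem:family} shows that $T\to1$ and $f_\infty\to g'''(0)$ as $\mu\to0$. If $g'''(0)<0$, then $\min g'<-1$. For small $\mu$ we thus have $f_\infty<0$, and the solution breaks down strictly before $T$, while it is still analytic near the axis. This confirms the suggestion of \cite{CIQ} for these data. Taking $g'''(0)>0$ and $\min g'<-1$ shows that $f_\infty>0$ does not by itself ensure survival until $T$.

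We have not proved that \emph{every} periodic solution with $f_\infty<0$ breaks down before $T$. For a surviving one, \eqref{profile} only gives $\tau\|u_X\|_{L^\infty}\to\infty$, since $\Psi'\to-\infty$ at $x_*$.
\end{remark}

\subsection{Aspects of the proof}

We use the semi-Lagrangian coordinates of Zakharov \cite{Zak} and Brenier \cite{Bre}, in which the fluid is a family of Burgers layers coupled only through the pressure. We first extend the solution formula of \cite{CISY,SS} to the third derivative on the axis, which produces $\kappa$. The higher Taylor coefficients form a triangular damped system, a structure already used in \cite{CIQ}. A majorant argument shows that they converge to those of an exact pressureless solution, on a small disc in self-similar variables.

The main step is to leave this disc. The pressure loses a derivative, but it is small because the fast layers carry little mass. On a complex domain whose boundary is crossed outwards by the characteristics of all layers, the transport operator regains that derivative. We express this with a weighted norm of the kind used by Nagumo and Walter \cite{Wal} for the Cauchy--Kovalevskaya theorem. The resulting stability lemma carries the estimates to the full disc $|x|<x_*$, then to a fixed strip, and finally to the whole channel.

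Theorem \ref{th:break} rests on the quantities $\int_0^1(u-c)^{-1}dZ$. They are the rigid-lid form of the classical Riemann invariants of Benney's equations; see \cite{Zak,CEGP}. From them we build an approximate version of the kinetic formulation \cite{LPT} of the Burgers equation. It has no entropy defect, and so it cannot accommodate a shock.

\medskip
\noindent\textbf{Organization of the paper.} Sections \ref{sec:not} and \ref{sec:ren} set up the equations. Section \ref{sec:axis} computes the first and third derivatives on the axis, and Section \ref{sec:hier} bounds the others. Section \ref{sec:ext} extends the solution. Theorems \ref{th:profile} and \ref{th:cusp} are proved in Section \ref{sec:eul}, Theorem \ref{th:global} in Section \ref{sec:glob}, and Theorem \ref{th:break} in Section \ref{sec:break}.

\section{Notation}\label{sec:not}

Layers are labeled by their initial height $\alpha$. The label set $\cA$ is either $[0,1]$ or the compact convex set
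\begin{equation}\label{labels}
\cA=\{0\}\cup\{\alpha\in\mathbb C\setminus\{0\}:\ |\arg\alpha|\le\vartheta,\ \operatorname{dist}(\alpha,[0,1])\le r_0\},\qquad0<\vartheta<\pi/2 .
\end{equation}
Given $\vartheta$, we take $r_0$ so small that $u_0$ is holomorphic near $\{0\}\times\cA$ and $\Re A\ge c|\alpha|$ on $\cA$. Complex labels are needed only for Theorem \ref{th:profile}. Integrals in $\alpha$ without limits are over $[0,1]$.

We parametrize $t\in[0,T)$ by $\sigma\in(0,\infty]$ through $t=\int_\sigma^\infty S^2$, and set
\begin{equation}\label{params}
\begin{gathered}
s=-\log\sigma,\qquad D=\sigma+A(\alpha),\qquad n=\frac\sigma D,\qquad\av{f}=\int\frac{f\,d\alpha}{SD},\\
\lambda=\sigma S^2,\qquad\nu=-\frac{\sigma S'}S=\av n,\qquad c_0=A'(0),\qquad\ell=c_0S .
\end{gathered}
\end{equation}
Then $\av1=1$, $|n|\le1$, $\Re n\ge0$, $|nA|\le\sigma$, and
\begin{equation}\label{odes}
\frac{dt}{ds}=\lambda,\qquad\partial_s\log\lambda=-1+2\nu,\qquad\partial_sn=-n(1-n).
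\end{equation}
We have $A=c_0\alpha+O(\alpha^2)$ and $|D|\asymp\sigma+|\alpha|$. Together with $\tau=\int_s^\infty\lambda$, this gives, as $s\to\infty$,
\begin{equation}\label{asym}
\ell=s+O(1)=|\log\tau|+O(\log s),\qquad\nu\asymp1/s,\qquad\tau=\lambda\,(1+O(1/s)).
\end{equation}

Let $\Gamma$ solve $\Gamma+y\Gamma^3=1$ with $\Gamma(0)=1$, so that $\Psi(x)=-x\Gamma(\kappa x^2)$. By Lagrange inversion,
\begin{equation}\label{Gamma}
\Gamma(y)=\sum_{j\ge0}\binom{3j}j\frac{(-y)^j}{2j+1}.
\end{equation}
The radius of convergence is $4/27$, and $\Gamma(-4/27)=3/2$. Hence $0<|\Gamma|<3/2$ for $|y|<4/27$. Moreover $\Gamma$ is analytic on $[0,\infty)$, with values in $(0,1]$.

\section{Renormalized equations in semi-Lagrangian coordinates}\label{sec:ren}

\subsection{The system of layers}

Let $v(t,X,\alpha)$ and $h(t,X,\alpha)$ be the velocity and thickness of the layer $\alpha$. We study
\begin{equation}\label{SL}
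v_t+vv_X=\partial_X\int hv^2\,d\alpha,\qquad h_t+(hv)_X=0,\qquad(v,h)|_{t=0}=(u_0(X,\alpha),1).
\end{equation}
Solutions are understood to be continuous in all variables, $C^1$ in $t$ and holomorphic in $X$. \emph{Characteristics} are the curves $\dot X=v(t,X,\alpha)$. We call a solution \emph{complete} if every backward characteristic stays in its domain down to $t=0$.

\begin{lemma}\label{lem:SL}
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.3em]
\item A solution near a segment $[t_0,t_1]\times\{X_0\}$ is determined near that segment by its values at $t_0$. If $\int h\,d\alpha=1$ and $\int hv\,d\alpha=0$ at $t_0$, the same holds up to $t_1$.
\item A complete solution is jointly analytic in $(X,\alpha)$. Suppose that it also satisfies the two identities in \textup{(a)} and is real for real $(X,\alpha)$. Then, for real $X$,
\[
\mathcal Z=\int_0^\alpha h\,d\alpha',\qquad u(t,X,\mathcal Z)=v,\qquad w(t,X,\mathcal Z)=\mathcal Z_t+v\mathcal Z_X,\qquad p=-\int hv^2\,d\alpha
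\]
define an analytic solution of \eqref{PE}.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) On a disc $|X-X_0|\le r$, the difference $f$ of two solutions satisfies $f_t=\partial_X(\mathcal Mf)$. Here $\mathcal M(t,X)$ is a bounded operator on $C(\cA)^2$, holomorphic in $X$. Iterating $N$ times, with Cauchy's inequality on steps $r/2N$, gives
\[
|f|\le C\,\frac{(2N\|\mathcal M\|(t-t_0)/r)^N}{N!}\qquad\text{for }|X-X_0|\le r/2 .
\]
So $f=0$ there for a fixed short time. By the identity theorem $f=0$ on the whole disc, and we repeat. The functions $f_1=\int h\,d\alpha-1$ and $f_2=\int hv\,d\alpha$ satisfy $\partial_tf_1=-\partial_Xf_2$ and $\partial_tf_2=-p_Xf_1$. They vanish by the same argument.

(b) The characteristics solve $\ddot X=-p_X(t,X)$ with $X(0)=\xi$ and $\dot X(0)=u_0(\xi,\alpha)$. They are therefore analytic in $(\xi,\alpha)$, and $X_\xi=\exp\int v_X\,dt=1/h$. The inverse function theorem gives the joint analyticity. For real arguments $h>0$, so $\mathcal Z$ is an analytic diffeomorphism of $[0,1]$. The chain rule gives $u_t+uu_X+wu_Z=v_t+vv_X$ and $hw_Z=h_t+vh_X+v_\alpha\mathcal Z_X=-hu_X$. Finally $w=0$ at $\alpha=0,1$, where $\mathcal Z$ is constant.
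\end{proof}

By (a) and the identity theorem, the solutions constructed below agree on overlaps, satisfy the two identities, and inherit the reality, parity and periodicity of $u_0$. The iteration in (a), performed on complex neighborhoods of $\{X_0\}\times[0,1]$, also proves the uniqueness of analytic solutions of \eqref{PE}.

\subsection{Self-similar variables}

We set
\[
X=\lambda^{3/2}x,\qquad v=\lambda^{1/2}V(s,x,\alpha),\qquad h=\frac{H(s,x,\alpha)}{SD}.
\]
By \eqref{odes}, system \eqref{SL} becomes
\begin{equation}\label{SS}
\begin{aligned}
V_s+(\gamma x+V)V_x+c_1V&=\partial_x\av{HV^2},\\
H_s+(\gamma x+V)H_x+(V_x+c_2)H&=0,
\end{aligned}
\end{equation}
with $\gamma=\frac32-3\nu$, $c_1=-\frac12+\nu$ and $c_2=n-\nu$. Our profile is
\begin{equation}\label{star}
V^*=-n\Phi,\qquad H^*=\Phi_x,\qquad\Phi=x\,\Gamma(\kappa n^3x^2).
\end{equation}
Differentiating $x=\Phi+\kappa n^3\Phi^3$ gives $\Phi_s+(\frac32x+V^*)\Phi_x=(\frac32-n)\Phi$. It follows that $(V^*,H^*)$ solves \eqref{SS} exactly once $\nu$ and the pressure term are set to zero.

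\section{The first and third derivatives on the axis}\label{sec:axis}

Inserting $v=\sum_{j\ge0}v_jX^{2j+1}$ and $h=\sum_{j\ge0}h_jX^{2j}$ into \eqref{SL} gives
\begin{equation}\label{hier}
\begin{aligned}
\partial_tv_j&=-(j+1)\sum_{i=0}^jv_iv_{j-i}+(2j+2)\sum_{i_1+i_2+i_3=j}\int h_{i_1}v_{i_2}v_{i_3}\,d\alpha,\\
\partial_th_j&=-(2j+1)\sum_{i=0}^jv_ih_{j-i}.
\end{aligned}
\end{equation}
Each level is an ordinary differential equation in $C(\cA)^2$, and it is linear for $j\ge1$. All levels therefore exist as long as level $0$ does. We write $V_j,H_j,V_j^*,H_j^*$ for the corresponding coefficients in $x$, and put $\tilde V=V-V^*$ and $\tilde H=H-H^*$.

\begin{proposition}\label{prop:axis}
Define
\begin{gather*}
I(\sigma)=4\int_\sigma^\infty S^3\int\frac{B\,d\alpha}{D^2}\,d\sigma',\qquad W=\frac I{S^4},\\
E=-B+W-\tfrac34DW'+\tfrac14D^2W''-\tfrac1{24}D^3W''',
\end{gather*}
where primes denote $\partial_\sigma$. The solution of \eqref{hier} exists on $[0,T)$, and
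\begin{equation}\label{explicit}
V_0=\nu-n,\qquad H_0=1,\qquad V_1=S^4n^4(E-DE'),\qquad H_1=-3S^4n^3E.
\end{equation}
If $|B|\le M_0|A|$ on $\cA$, then, with an absolute constant $C$,
\begin{equation}\label{level1}
|\tilde V_1|+|\tilde H_1|\le C\Bigl(|\kappa|\nu+M_0\int_0^\sigma S^4\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: Two identities.} Differentiation gives $E''=-\frac1{24}D^3W^{(5)}$. Next, use $\int D^{-i-1}d\alpha=(-1)^iS^{(i)}/i!$ and $4WS'+W'S=I'/S^3=-4\int BD^{-2}d\alpha$. This yields
\begin{equation}\label{constraint}
\int\frac{E\,d\alpha}{D^4}=-\int\frac{B\,d\alpha}{D^4}-\frac1{24}(4WS'+W'S)''=0 .
\end{equation}

\textbf{Step 2: The flow to third order.} Let $\mathcal X=S\,(D\xi+E\xi^3)$. The functions $t$, $S$, $SD$, $W$ and $E$ are analytic in $1/\sigma$ at $\sigma=\infty$. Since $a_0$ and $b_0$ have zero mean, as $t\to0$ we have
\[
S=t+O(t^2),\qquad SD=1-a_0t+O(t^2),\qquad W\to\int B\,d\alpha=\frac{b_0(0)}6,\qquad E\to\frac{b_0}6 .
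\]
So $\mathcal X=\xi$ and $\dot{\mathcal X}=u_0(\xi,\alpha)+O(\xi^5)$ at $t=0$. From $\partial_t=-S^{-2}\partial_\sigma$ we get $\partial_t^2(SF)=\ddot SF+S^{-3}F''$ for any $F(\sigma)$. Hence
\[
\ddot{\mathcal X}=f(t,\mathcal X)+O(\xi^5),\qquad f(t,X)=\frac{\ddot S}SX-\frac{W^{(5)}}{24S^6}X^3,
\]
and $f$ does not depend on $\alpha$. Let $\Xi$ be the local inverse of $\mathcal X$, and set $h=\Xi_X$ and $v=\dot{\mathcal X}\circ\Xi$. Then
\[
\Xi=\frac X{SD}-\frac{EX^3}{S^3D^4}+O(X^5),\qquad v=\frac{\nu-n}\lambda X+\frac{E-DE'}{S^4D^4}X^3+O(X^5).
\]
By construction $h_t+(hv)_X=0$ and $v_t+vv_X=f+O(X^5)$. By \eqref{constraint}, $\int h\,d\alpha=1+O(X^4)$, and so $\int hv\,d\alpha=O(X^5)$. Integrating $(hv)_t+(hv^2)_X=hf+O(X^5)$ in $\alpha$ gives $f=\partial_X\int hv^2d\alpha+O(X^5)$. We have thus solved levels $0$ and $1$ of \eqref{hier}, and \eqref{explicit} follows.

\textbf{Step 3: The estimate.} For $1\le i\le4$ we have $\sigma^i|S^{(i)}|\le i!\,\nu S$, and $\nu\le1$. For $0\le i\le3$ we have $\sigma^i|\partial_\sigma^i\int BD^{-2}d\alpha|\le CM_0S$. Since $I(0)=\kappa$ and $\sigma S^4\le\int_0^\sigma S^4$, the quantities
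\[
|S^4W-\kappa|,\qquad S^4\sigma^i|W^{(i)}|\quad(1\le i\le4),\qquad S^4|nB|
\]
are bounded by the right-hand side of \eqref{level1}. Now write $D=\sigma/n$ in \eqref{explicit}. Only nonnegative powers of $n$ occur. Since $V_1^*=\kappa n^4$ and $H_1^*=-3\kappa n^3$, this proves \eqref{level1}.
\end{proof}

\section{Uniform bounds for the hierarchy}\label{sec:hier}

For a nonnegative sequence $(N_j)_{j\ge1}$, let $N(y)=\sum N_jy^j$, and let $\Sigma_j$ be the coefficient of $y^j$ in $N^2+N^3$. It involves only $N_1,\dots,N_{j-1}$. We shall use the implication
\begin{equation}\label{majorant}
N_j\le C(K^j+\Sigma_j)\ \text{ for all }j\quad\Longrightarrow\quad N_j\le(C'K)^j\ \text{ for all }j,
\end{equation}
where $C'$ depends only on $C$. Indeed, $N$ is dominated coefficientwise by the solution of $\hat N=C(\frac{Ky}{1-Ky}+\hat N^2+\hat N^3)$ vanishing at $0$, which is a holomorphic function of $Ky$.

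\begin{lemma}\label{lem:finite}
For every $t_1<T$, the series $(v,h)$ define a complete solution in a neighborhood of $[0,t_1]\times\{0\}$.
\end{lemma}

\begin{proof}
Let $N_j$ be the supremum of $e^{-\Lambda jt}(|v_j|+|h_j|)$ on $[0,t_1]\times\cA$. The initial coefficients are at most $K^j$ for some $K$. Integrating \eqref{hier} gives $N_j\le K^j+C\Lambda^{-1}(N_j+\Sigma_j)$. For large $\Lambda$, \eqref{majorant} gives convergence on a disc $|X|\le r$. There $|v|\le C|X|$, so the solution is complete on $|X|<re^{-Ct}$.
\end{proof}

\begin{definition}\label{def:trap}
Let $K\ge\max(1,7|\kappa|)$, and let $\eps>0$ be a function on $[s_1,\infty)$ with $-\eps/3\le\eps'\le0$. The solution is \emph{$(K,\eps)$-trapped from $s_1$} if:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.3em]
\item $\nu\le\eps$ and $|\tilde V_1|+|\tilde H_1|\le K\eps$ for all $s\ge s_1$;
\item $|\tilde V_j|+|\tilde H_j|\le K^j\eps$ at $s=s_1$ for all $j\ge2$;
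\item at $s_1$, the disc $|x|<K^{-1/2}$ lies in the domain of a complete solution.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:trap}
There are absolute constants $\eps_0,c,C>0$ with the following property. If the solution is $(K,\eps)$-trapped from $s_1$ and $\eps(s_1)\le\eps_0$, then
\begin{equation}\label{coef}
|\tilde V_j|+|\tilde H_j|\le(CK)^j\eps(s)\qquad(j\ge1,\ s\ge s_1).
\end{equation}
With $\rho_1=cK^{-1/2}$, the solution is defined and complete for $s\ge s_1$, $|x|\le2\rho_1$, and there $|\tilde V|+|\tilde H|\le C\eps$.
\end{proposition}

\begin{proof}
For $j\ge1$, \eqref{SS} gives
\begin{equation}\label{hierSS}
\begin{aligned}
\partial_sV_j+p_jV_j&=-(j+1)\sum_{0<i<j}V_iV_{j-i}+(2j+2)\sum_{i_1+i_2+i_3=j}\av{H_{i_1}V_{i_2}V_{i_3}},\\
\partial_sH_j+q_jH_j&=-(2j+1)\sum_{0<i\le j}V_iH_{j-i},
\end{aligned}
\end{equation}
where $p_j=3j+1-(2j+2)n-4j\nu$ and $q_j=j(3-2n-4\nu)$. If $j\ge2$ and $\eps_0\le1/24$, both have real part at least $j/3$.

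By \eqref{Gamma}, $|V_j^*|\le|n|K^j$ and $|H_j^*|\le K^j$. Fix $s_2>s_1$ and set
\[
N_j=K^j+\sup_{[s_1,s_2]\times\cA}\frac{|\tilde V_j|+|\tilde H_j|}\eps .
\]
For $j\ge1$ we have $|V_j|,|H_j|\le N_j$ and $\av{|V_j|}\le\eps N_j$. Also $|V_0|\le2$ and $\av{|V_0|}\le2\eps$. Every pressure term therefore carries a factor $\eps$. Those containing level $j$ are $\av{H_jV_0^2}+2\av{V_0V_j}$, and they are bounded by $C\eps(K^j+\eps N_j)$. Subtracting the equations of $(V_j^*,H_j^*)$, we obtain
\begin{align*}
|\partial_s\tilde V_j+p_j\tilde V_j|&\le Cj\eps\,(K^j+\Sigma_j+\eps_0N_j),\\
|\partial_s\tilde H_j+q_j\tilde H_j|&\le Cj\,(|\tilde V_j|+\eps K^j+\eps\Sigma_j).
\end{align*}
Since $\eps(s')\le e^{(s-s')/3}\eps(s)$ for $s'\le s$, we have $\int_{s_1}^sje^{-j(s-s')/3}\eps(s')\,ds'\le6\eps(s)$ for $j\ge2$. Integrating the two inequalities in turn gives $N_j\le C(K^j+\Sigma_j+\eps_0N_j)$. For small $\eps_0$ the last term is absorbed. As $N_1\le2K$, \eqref{majorant} proves \eqref{coef}, uniformly in $s_2$.

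Summing the series, with $\tilde V_0=\nu$, gives the bound on the disc. For small $c$ we have $|V/x-V_0|\le1/4$ there. Hence $\Re(\gamma+V/x)>0$, and backward characteristics remain in the disc.
\end{proof}

\begin{lemma}\label{lem:general}
Let $u_0$ be admissible. There are $K$ and $C_1$ such that the solution is $(K,C_1/s)$-trapped from every sufficiently large time. Moreover, on a fixed disc around $x=0$ and for large $s$,
\begin{equation}\label{tail}
|H(s,x,\alpha)-H(s,x,1)|\lesssim|n|^{1/3}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{asym} and \eqref{level1}, condition (a) holds with $\eps=C_1/s$ for large $s$. Fix such an $s_1\ge3$ with $\eps(s_1)\le\eps_0$. By Lemma \ref{lem:finite}, (b) and (c) hold for $K$ large. By Proposition \ref{prop:trap}, the solution is then trapped from every later time, with $K$ replaced by one fixed larger constant.

Write $\Delta f=f(\alpha)-f(1)$. Since $n(1)\lesssim|n|$, we have $|\Delta n|\lesssim|n|$. By Step 3 of Proposition \ref{prop:axis}, $V_1$ and $H_1$ are polynomials in $n$ with bounded coefficients independent of $\alpha$, up to terms $O(|n|^2)$. So $|\Delta V_1|+|\Delta H_1|\lesssim|n|$.

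Apply $\Delta$ to \eqref{hierSS}. The pressure cancels, and $|V_j|+|H_j|\le K_1^j$ for $j\ge1$ and some $K_1$. By \eqref{odes}, the weight $|n|^{1/3}$ decays at rate at most $1/3$, so it can replace $\eps$ in the integration above. The numbers $N_j'=\sup(|\Delta V_j|+|\Delta H_j|)/|n|^{1/3}$ thus satisfy
\[
N_j'\le C\Bigl(K_1^j+\sum_{0<i<j}N_i'K_1^{j-i}\Bigr).
\]
They grow at most geometrically, which gives \eqref{tail}.
\end{proof}

\section{Analytic extension}\label{sec:ext}

\subsection{Stability of pressureless solutions}

In this subsection we consider \eqref{SS} on an interval $J=[s_0,s_0+L]$, with arbitrary continuous coefficients $\gamma,c_1,c_2$ depending on $(s,\alpha)$. The bracket is the average against any probability density on $[0,1]$ that is continuous in $(s,\alpha)$. This includes \eqref{SL}.

Let $\delta:J\times\mathbb C\to\mathbb R$ and $Q=\{\delta>0\}$. The continuous functions on $Q\times\cA$ that are holomorphic in $x$ and have finite norm
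\[
\|f\|=\sup_{Q\times\cA}\bigl(|f|+\delta^{1/2}|f_x|\bigr)
\]
form a Banach algebra.

\begin{lemma}\label{lem:stab}
Suppose that $\delta$ is $M$-Lipschitz and that $\delta,L,|\gamma|,|c_1|,|c_2|\le M$. Let $\bar V,\bar H$ belong to this algebra and be bounded by $M$, together with their first two $x$-derivatives. Assume:
\begin{enumerate}[label=\textup{(H\arabic*)},leftmargin=3em]
\item In $\{0<\delta<1/M\}$, $\delta$ decreases at rate at least $1/M$ along the curves $\dot x=\gamma x+\bar V$.
\item $\av{|\bar V|+|\bar V_x|}\le\eps$ on $Q$, and $(\bar V,\bar H)$ solves \eqref{SS} without the pressure term, up to errors $R_1,R_2$ of norm at most $\eps$.
\item The data at $s_0$ are continuous and holomorphic in $x$. They and their $x$-derivatives differ from those of $(\bar V,\bar H)$ by at most $\eps$.
\end{enumerate}
If $\eps$ is small in terms of $M$, then \eqref{SS} has a solution on $Q$ with these data, and
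\[
\|V-\bar V\|+\|H-\bar H\|\le C_M\eps .
\]
Its backward characteristics remain in $Q$ down to $s_0$.
\end{lemma}

\begin{proof}
Constants depend only on $M$. Let $b=\gamma x+\bar V$.

\textbf{Step 1: The transport operator gains a derivative.} Consider
\[
f_s+bf_x+qf=\partial_xF_1+F_2,\qquad f(s_0)=f_0,
\]
with $q$ holomorphic in $x$ and $q,q_x$ bounded. By (H1), the backward integral curve of $b$ from $(s,x)\in Q$ stays in $Q$. Along it,
\begin{equation}\label{gain}
\delta(s')\ge\min\Bigl(\delta(s,x)+\frac{s-s'}M,\frac1M\Bigr)\ge c\,\bigl(\delta(s,x)+s-s'\bigr).
\end{equation}
Integration along these curves defines a solution $f$ that is holomorphic in $x$. Cauchy's inequality on discs of radius $\delta/2M$ gives $|\partial_x^2F_1|\le C\|F_1\|\delta^{-3/2}$. By \eqref{gain},
\[
\int_{s_0}^s\delta(s')^{-1/2}ds'\le C,\qquad\int_{s_0}^s\delta(s')^{-3/2}ds'\le C\delta(s,x)^{-1/2}.
\]
Gronwall's lemma, applied to the equations for $f$ and $f_x$, yields
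\begin{equation}\label{maxreg}
\|f\|\le C\bigl(\sup(|f_0|+|\partial_xf_0|)+\|F_1\|+\|F_2\|\bigr).
\end{equation}

\textbf{Step 2: Contraction.} The differences $\hat V=V-\bar V$ and $\hat H=H-\bar H$ must solve
\begin{align*}
\hat V_s+b\hat V_x+(\bar V_x+c_1)\hat V&=\partial_x\Bigl(\av{(\bar H+\hat H)(\bar V+\hat V)^2}-\tfrac12\hat V^2\Bigr)-R_1,\\
\hat H_s+b\hat H_x+(\bar V_x+c_2)\hat H&=-\partial_x\bigl((\bar H+\hat H)\hat V\bigr)-R_2 .
\end{align*}
Take $(\hat V,\hat H)$ in the ball $\|\hat V\|+\|\hat H\|\le N\eps\le1$. Insert it in the first right-hand side and call the solution $\hat V^\sharp$. Then insert $(\hat V^\sharp,\hat H)$ in the second right-hand side and call the solution $\hat H^\sharp$.

By (H2), $\|\av{f\bar V}\|\le C\eps\|f\|$. Hence \eqref{maxreg} gives $\|\hat V^\sharp\|\le C(\eps+N^2\eps^2)$, and $\hat V^\sharp$ is a $C(1+N)\eps$-Lipschitz function of $(\hat V,\hat H)$. Applying \eqref{maxreg} to the second equation gives the same two bounds for $\hat H^\sharp$. For $N$ large and then $\eps$ small, the map is a contraction of the ball.

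Finally $|V-\bar V|\le C\eps$, so $\delta$ still decreases along the true characteristics in $\{0<\delta<1/M\}$. This proves the last assertion.
\end{proof}

\begin{remark}[Real domains]\label{rk:real}
Let $x_-(s)<x_+(s)$ be $C^1$ curves. Suppose that $(\bar V,\bar H)$ is bounded and holomorphic in a complex neighborhood of the real region between them, and that $b=\gamma x+\bar V$ is real for real $x$. Suppose also that $b(x_+)\ge x_+'+c$ and $b(x_-)\le x_-'-c$ for some $c>0$. Then
\[
\delta=\min\bigl(x_+-\Re x,\ \Re x-x_-,\ \eta e^{-\Lambda(s-s_0)}-|\Im x|\bigr)
\]
satisfies (H1) for $\Lambda$ large and every small $\eta>0$, with $M$ depending on $\eta$. For the first two entries this follows by continuity. For the third it follows from $|\Im b|\le C|\Im x|$.
\end{remark}

\subsection{Extension in the self-similar zone}

\begin{proposition}\label{prop:spread}
Let the solution be $(K,\eps)$-trapped from $s_1$, and let $\Omega$ be one of the following sets:
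\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.3em]
\item a disc $|x|\le r$ with $r<x_*$;
\item an interval $[-r,r]$ with $r>0$ arbitrary, provided that $\cA=[0,1]$ and $\kappa\ge1/K$.
\end{enumerate}
There are $L,\eps_1,C>0$ and a complex neighborhood of $\Omega$ such that, if $\eps(s_1)\le\eps_1$, the solution extends to that neighborhood for $s\ge s_1+L$, with
\[
|\tilde V|+|\tilde H|\le C\eps(s).
\]
In case \textup{(ii)} the constants and the neighborhood depend only on $K$ and $r$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:stab} on $[s_0,s_0+L]$, for any $s_0\ge s_1$, with $(\bar V,\bar H)=(V^*,H^*)$. The errors are $O(\nu)$, and $\av{|V^*|+|V_x^*|}\le C\av n=C\nu$. This gives (H2), and Proposition \ref{prop:trap} gives (H3), both with the constant $C\eps(s_0)\le Ce^{L/3}\eps(s_0+L)$. It remains to choose domains satisfying (H1).

(i) Take $\max(r,\rho_1)<r'<x_*$. Since $|n|\le1$, there is $c>0$ with $|V^*/x|\le\frac32-3c$ for $|x|\le r'$. Let $\delta=\rho_1e^{c(s-s_0)}-|x|$, and define $L$ by $\rho_1e^{cL}=r'$. If $3\nu\le c$, then $\frac d{ds}|x|\ge2c|x|$ along the curves in (H1). Hence $\dot\delta\le c(\delta-|x|)\le-c\rho_1/2$ where $\delta\le\rho_1/4$.

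(ii) For real $x$ we have $|V^*|\le|x|$, so $\gamma+V^*/x\ge3/8$. Use Remark \ref{rk:real} with $x_\pm=\pm\rho_1e^{(s-s_0)/4}$, and take $L$ so that $x_+(s_0+L)>r$.
\end{proof}

\subsection{Extension up to the blow-up time}

\begin{proposition}\label{prop:outer}
Let $\cA=[0,1]$ and $\kappa\ge1/K$. There are $R,L,\eps_1>0$, depending only on $K$, with the following property. If the solution is $(K,\eps)$-trapped from $s_1$ and $\eps(s_1)\le\eps_1$, then it extends to a complete solution whose domain contains the real set
\[
\bigl\{t(s_1+L)\le t\le T,\ |X|\le R\lambda(s_1+L)^{3/2}\bigr\}\setminus\{(T,0)\}.
\]
\end{proposition}

\begin{proof}
Proposition \ref{prop:spread}(ii) with $r=2R$ covers the region $|X|\le2R\lambda^{3/2}$. Fix $s\ge s_1+L$ and freeze all the quantities \eqref{params} at this time. In the variables
\[
t=t(s)+\lambda\theta,\qquad X=\lambda^{3/2}x,\qquad v=\lambda^{1/2}V,\qquad h=H/(SD),
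\]
system \eqref{SL} is \eqref{SS} with time $\theta$ and $\gamma=c_1=c_2=0$. For $x>0$ and $(\theta,n)\in[0,2]\times[0,1]$, the equation
\begin{equation}\label{outer}
x=(1-n\theta)\Phi+\kappa n^3\Phi^3
\end{equation}
has exactly one positive root $\Phi$. It is simple, since $\partial_\Phi x=x/\Phi+2\kappa n^3\Phi^2>0$, and so it is analytic in all variables. The pair $(\bar V,\bar H)=(-n\Phi,\Phi_x)$ is an exact pressureless solution, equal to $(V^*,H^*)$ at $\theta=0$. Conditions (H2) and (H3) hold with constant $C\eps(s)$ near $[R/2,3R/2]$.

The function $y=n\Phi$ satisfies $\kappa y^3-y\le x$. We fix $R$ so large that $y\le R/16$ for $x\le3R/2$. Remark \ref{rk:real} then applies with $x_\pm=R\pm(R/2-R\theta/8)$. Lemma \ref{lem:stab} gives a solution with
\begin{equation}\label{outerest}
|V+n\Phi|+|H-\Phi_x|\le C\eps(s)
\end{equation}
for $0\le\theta\le2$ and $x$ in a fixed complex neighborhood of $R$.

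By \eqref{odes}, $T-t(s)\le\lambda/(1-2\eps_1)<2\lambda$. So the solution exists up to time $T$ near $X=R\lambda(s)^{3/2}$. As $s$ increases, this point decreases to $0$. Lemma \ref{lem:SL}(a) glues these solutions together, and oddness gives $X<0$.
\end{proof}

\section{Reconstruction in physical variables}\label{sec:eul}

In this section $u_0$ is admissible. By Lemma \ref{lem:general}, the results of Section \ref{sec:ext} apply for large $s$, with $\eps=C_1/s$.

\subsection{The vertical profile}

Let $y(n)=n\Phi$, with $\Phi$ given by \eqref{star} or \eqref{outer}. Let $x\ne0$ lie in one of the corresponding sets of Section \ref{sec:ext}. There $|y(n)|\asymp|nx|$. Differentiating $x=(1/n-\theta)y+\kappa y^3$, with $\theta=0$ in the case \eqref{star}, gives
\begin{equation}\label{logy}
\Phi_x=n\,\partial_n\log y .
\end{equation}

\begin{lemma}\label{lem:vert}
If $\alpha\in\cA$ and $\mathcal Z(t,X,\alpha)=Z$, then $V=-y(1)\bigl(e^{-\ell Z}+O(1/s)\bigr)$.
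\end{lemma}

\begin{proof}
We have $\ell Z=\int_0^\alpha H\,c_0D^{-1}d\alpha'$ and $H=\Phi_x+O(1/s)$. Along the segment $[0,\alpha]$,
\[
\frac{c_0\,d\alpha'}D=-\frac{dn}n+O(|d\alpha'|),\qquad\int_0^\alpha\frac{|d\alpha'|}{|D|}\lesssim1+\log\frac1{|n|}\lesssim s .
\]
By \eqref{logy},
\[
\ell Z=\log\frac{y(1)}{y(n)}+O\Bigl(\frac{1+\log(1/|n|)}s+|\alpha|\Bigr),
\]
and the error is bounded. Since $y(n)/y(1)=O(|n|)$ and $|n\alpha|\lesssim\sigma$, we get $e^{-\ell Z}=y(n)/y(1)+O(1/s)$. It remains to note that $V=-y(n)+O(|x|/s)$, where oddness is used near $x=0$.
\end{proof}

\subsection{Holomorphy at fixed height}

For complex $X$, the layer passing through a real height $Z$ has a complex label. We must show that this label stays in $\cA$.

Fix $r<x_*$ and put $\chi=\kappa x^2\Gamma(\kappa x^2)^2$, so that $1+\chi=1/\Gamma(\kappa x^2)$. On $|x|\le r$ we have $|\chi|<\frac4{27}\cdot\frac94=\frac13$. Choose $\vartheta_0<\vartheta<\pi/2$ with $3|\chi|\le\sin\vartheta_0$ there, and use the label set \eqref{labels}. Then
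\begin{equation}\label{arg}
|\arg(1+q\chi)|\le\vartheta_0\qquad\text{for }0\le q\le3 .
\end{equation}

\begin{lemma}\label{lem:invert}
For large $s$, all $|x|\le r$ and all $Z\in(0,1]$, the equation $\mathcal Z=Z$ has exactly one solution $\alpha\in\cA$. It is holomorphic in $x$ for $|x|<r$.
\end{lemma}

\begin{proof}
\textbf{Step 1: A formula for the height.} Set
\[
z=\ell\mathcal Z,\qquad\zeta=\int_0^\alpha\frac{c_0\,d\alpha'}D,\qquad\Theta(\alpha)=\int_0^\alpha\bigl(H-H|_{\alpha=1}\bigr)\frac{c_0\,d\alpha'}D .
\]
Then $z=\zeta H|_{\alpha=1}+\Theta$. Since $z=\zeta=\ell$ at $\alpha=1$,
\begin{equation}\label{height}
z=\zeta+\Theta(\alpha)-\frac\zeta\ell\,\Theta(1).
\end{equation}
By Proposition \ref{prop:spread}, $H$ is bounded on a disc of radius larger than $r$. The three-circles theorem and \eqref{tail} then give $|H-H|_{\alpha=1}|\lesssim|n|^c$ on $|x|\le r$, for some $c>0$. In the variable $\beta=c_0\alpha/\sigma$, the integrand of $\Theta$ is therefore $O((1+|\beta|)^{-1-c})$.

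Consider a sequence along which $s\to\infty$, $x$ and $\arg\beta$ converge, and $\beta\to\beta_\infty\in\mathbb C\cup\{\infty\}$. We keep the letters $x$ and $\chi$ for the limits. Dominated convergence and \eqref{logy} give
\begin{equation}\label{Theta}
\Theta(\alpha)\to\log\frac{\Gamma(\kappa x^2)}{\Gamma(\kappa x^2(1+\beta_\infty)^{-3})},\qquad\Theta(1)\to-\log(1+\chi).
\end{equation}

\textbf{Step 2: The boundary of $\cA$.} We claim that $z\notin(0,\ell]$ on $\partial\cA$ for large $s$. Otherwise there is a sequence as above, with $\alpha\in\partial\cA\setminus\{0\}$, $\alpha\to\alpha_\infty$ and $z\in(0,\ell]$. If $\alpha_\infty=0$, then eventually $|\arg\beta|=\vartheta$. There are four cases.

\emph{Case $\beta_\infty=0$.} Then $\beta/z\to1/H^*|_{n=1}=1+3\chi$, which contradicts \eqref{arg}.

\emph{Case $0<|\beta_\infty|<\infty$.} Then $\zeta\to\log(1+\beta_\infty)$. By \eqref{height} and \eqref{Theta}, $z$ has a limit $z_\infty\ge0$, and $e^{-z_\infty}=y(n)/y(1)$ with $n=1/(1+\beta_\infty)$. Now $y(n)/n+\kappa y(n)^3=x=y(1)(1+\chi)$ and $\chi=\kappa y(1)^2$. This gives (by continuity if $x=0$)
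\[
\beta_\infty=(e^{z_\infty}-1)\bigl(1+\chi\,(1+e^{-z_\infty}+e^{-2z_\infty})\bigr),
\]
which again contradicts \eqref{arg}.

\emph{Case $\beta_\infty=\infty$, $\alpha_\infty=0$.} Here $\zeta=\log(D/\sigma)+O(|\alpha|)$. So $\Im\zeta\to\pm\vartheta$, and along a subsequence $\zeta/\ell\to\omega\in[0,1]$. Then $\Im z\to\pm\vartheta-(1-\omega)\arg(1+\chi)$, which is not zero by \eqref{arg}.

\emph{Case $\alpha_\infty\ne0$.} Then $\zeta/\ell\to1$ and $z-\ell\to P(\alpha_\infty)$, where $P(\alpha)=c_0\int_1^\alpha d\alpha'/A$. We have $\Re P'>0$ on the convex set $\cA\setminus\{0\}$, so $P$ is injective there. It maps $(0,1]$ onto $(-\infty,0]$. Hence $\alpha_\infty\in(0,1]$, which is disjoint from $\partial\cA$.

\textbf{Step 3: Conclusion.} By the argument principle, the number of zeros of $z-\ell Z$ in $\cA$ does not depend on $x$. At $x=0$ we have $z=\zeta$, which is injective on $\cA$ because $\Re D>0$, and which maps $[0,1]$ onto $[0,\ell]$. So there is always exactly one zero. It is simple, hence holomorphic in $x$.
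\end{proof}

\subsection{Proofs of the local theorems}

\begin{proof}[Proof of Theorem \ref{th:profile}]
Existence and uniqueness follow from Lemma \ref{lem:finite} and Section \ref{sec:ren}. Let $\alpha(x,Z)$ be given by Lemma \ref{lem:invert}, and let $\alpha(x,0)=0$. For real $x$ this is the real label. So $\lambda^{1/2}V(s,x,\alpha(x,Z))$ is a holomorphic extension of $u$. By Lemma \ref{lem:vert}, it equals
\[
\lambda^{1/2}\Psi(x)\bigl(e^{-\ell Z}+O(1/s)\bigr).
\]
We apply this with a slightly larger $r$ and use \eqref{asym}. Replacing $\lambda$ by $\tau$ produces a relative error $O(1/s)$. Moreover $|e^{-\ell Z}-e^{-\ell'Z}|\le|\ell-\ell'|/\min(\ell,\ell')$ for $\ell,\ell'>0$. This proves \eqref{profile}.

For $\rho<x_*$, \eqref{bound} follows from \eqref{profile} and Cauchy's inequalities. At $Z=0$, \eqref{profile} also gives
\[
\tau^{3i+1}\partial_X^{2i+1}u(t,0,0)\to\Psi^{(2i+1)}(0).
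\]
The case $i=1$ is $f_\infty=6\kappa$. If \eqref{bound} holds, the Taylor series of $\Psi$ therefore has radius at least $\rho$, that is, $\rho\le x_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cusp}]
Enlarge $K$ so that $\kappa\ge1/K$. The extension is given by Proposition \ref{prop:outer} and Lemma \ref{lem:SL}. Let $X\ge0$. We attach a reference time $s$ to $(t,X)$. If $X\le R\lambda^{3/2}$ at time $t$, it is the current time and we use Proposition \ref{prop:spread}(ii). Otherwise it is the earlier time at which $X=R\lambda^{3/2}$, and we use \eqref{outerest}.

In both cases $\varrho\asymp\lambda$, $\ell=|\log\varrho|+O(\log s)$ and $\tau=\lambda(1-\theta+O(1/s))$. Hence $-\lambda^{1/2}y(1)=G(\tau,X)(1+O(1/s))$, and Lemma \ref{lem:vert} gives the expansion in \eqref{cusp}.

For the derivative, write $u_X=v_X-u_Z\mathcal Z_X$. Cauchy's inequality gives $|v_X|\lesssim1/\lambda$. It also gives $|H_x|\lesssim n+1/s$, because $\Phi=x$ at $n=0$. Thus
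\[
|\mathcal Z_X|\le\lambda^{-3/2}\av{|H_x|}\lesssim\lambda^{-3/2}/s .
\]
The vorticity $u_Z$ is constant along particle paths and vanishes on the axis. So $|u_Z|\lesssim|\xi|$, where $\xi$ is the initial abscissa of the particle. The quantity $\int_0^Xh\,dX'$ is constant along characteristics and equals $\xi$. Evaluating it at the reference time gives $|\xi|\lesssim\lambda^{3/2}/(S\sigma)=S\lambda^{1/2}$. Since $S\asymp s$, we conclude that $|u_X|\lesssim1/\lambda$.
\end{proof}

\section{Stable blow-up in the periodic channel}\label{sec:glob}

We write $m=e^{-k\alpha}$ and $\kappa_0=g'''(0)/6$, and take $\cA=[0,1]$.

\begin{lemma}\label{lem:family}
Let $g$ be odd and analytic with $g'(0)=-1$, and let $\tilde u_0$ be as in Theorem \ref{th:global}. For small $\mu$ the datum \eqref{data} is admissible. As $\mu\to0$ with $\sigma$ fixed,
\begin{equation}\label{limits}
S\to\frac1{1+\sigma},\qquad t\to\frac1{1+\sigma},\qquad T\to1,\qquad\kappa\to\kappa_0 .
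\end{equation}
Moreover $\nu+|\tilde V_1|+|\tilde H_1|\le C(\sigma^{1/2}+\mu)$ for $\sigma\le1$, with $C$ depending only on $g$ and $r_1$.
\end{lemma}

\begin{proof}
We have $1-m\ge\frac12\min(1,k\alpha)\ge\frac\alpha2$. The contribution of $\tilde u_0$ to $A$ and $B$ is $O(\mu\alpha)$. Hence
\[
A=(1+O(\mu))(1-m),\qquad B=(\kappa_0+O(\mu))(1-m).
\]
So the datum is admissible, $|B|\le CA$ and $S\le C\log(1+1/\sigma)$. Dominated convergence gives \eqref{limits}. For $\sigma\le1$ we have $S\ge1/3$ and $\sigma\int D^{-2}d\alpha\le C(\sigma+1/k)$. This bounds $\nu$, and \eqref{level1} gives the rest.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:global}]
Let $\Xi(t,\cdot)$ be the inverse of $\xi\mapsto\xi+tg(\xi)$. The pair
\[
\bar v=m\,g(\Xi(mt,X)),\qquad\bar h=\Xi_X(mt,X)
\]
is an exact pressureless solution, and its initial value is within $O(\mu)$ of $(u_0,1)$. Since $\int m\,d\alpha\le\mu$, it satisfies (H2) with $\eps=O(\mu)$ on the domains used below. We choose parameters $\rho_0$, $\sigma_1$, $t_2$ and $\mu_0$, in this order.

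\textbf{Step 1: Times $t\le t_2<1$.} Fix $t<1$ and consider the strip $|\Im\xi|\le3\rho_0(1-t)^{1/2}$. On the real line $g'\ge-1$ and $g''$ is real, so $\Re g'\ge-1-C|\Im\xi|^2$. For $\rho_0$ small, depending on $g$ and $r_1$, we thus have $\Re g'\ge-b$ on the strip, with $b=1+\frac{1-t}{10}$. For $0\le t'\le t$ it follows that
\begin{equation}\label{strip}
\Re(1+t'g')\ge\tfrac9{10}(1-t'),\qquad\Re\frac{g'}{1+t'g'}\ge-\frac b{1-t'b}\ge-\frac{11}{9(1-t)} .
\end{equation}
By the first inequality, $\xi+t'g(\xi)$ is injective on the strip, and its image contains $|\Im X|\le2\rho_0(1-t)^{3/2}$. So $(\bar v,\bar h)(t)$ is holomorphic there. By the second,
\[
\frac d{dt}|\Im X|\ge-\frac{11}{9(1-t)}|\Im X|\qquad\text{along }\dot X=\bar v .
\]
As $\frac{11}9<\frac32$, the function $\delta=\rho_0(1-t)^{3/2}-|\Im X|$ satisfies (H1) on $[0,t_2]$. For $\mu$ small in terms of $t_2$, Lemma \ref{lem:stab} gives a complete periodic solution with
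\begin{equation}\label{stage1}
|v-\bar v|+|h-\bar h|\le C_{t_2}\mu\qquad\text{for }t\le t_2,\ |\Im X|<\rho_0(1-t)^{3/2}.
\end{equation}

\textbf{Step 2: Entering the trapped regime.} Fix a small $\sigma_1=e^{-s_1}$, and let $t_2>1/(1+\sigma_1)$. We compute $(V,H)(s_1)$ on $|x|\le\rho_0/2$, up to errors that vanish uniformly as $\mu\to0$. By \eqref{limits} and \eqref{stage1}, we may replace $(v,h)$ by $(\bar v,\bar h)$ and take
\[
t=\frac1{1+\sigma_1},\qquad\lambda=\sigma_1t^2,\qquad n=\frac{\sigma_1}{\sigma_1+1-m},\qquad SD=1-mt=\frac{t\sigma_1}n,\qquad\kappa=\kappa_0 .
\]
Let $\varphi=(1-mt)\lambda^{-3/2}\,\Xi(mt,\lambda^{3/2}x)$. Then $H=\varphi_x$ and $\Xi=\lambda^{1/2}tn\varphi$, and $|\varphi|\le\frac{10}9|x|$ by \eqref{strip}. Insert $g(\xi)=-\xi+\kappa_0\xi^3+O(\xi^5)$, and use $(1-m)n\le\sigma_1$ and $1-t\le\sigma_1$. This gives
\[
x=\varphi+\kappa_0n^3\varphi^3+O(\sigma_1),\qquad V=-n\varphi+O(\sigma_1).
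\]
We may assume $\kappa_0\rho_0^2\le1/10$. Comparing with $x=\Phi+\kappa_0n^3\Phi^3$ then gives $\varphi=\Phi+O(\sigma_1)$. By Cauchy's inequality, the true solution satisfies
\[
|\tilde V|+|\tilde H|\le C\sigma_1+o_{\mu\to0}(1)\qquad\text{at }s=s_1,\ |x|\le\rho_0/4,
\]
with $C$ independent of $\sigma_1$.

Fix $K\ge\max(16\rho_0^{-2},14\kappa_0,2/\kappa_0)$, and let $R,L,\eps_1$ be given by Proposition \ref{prop:outer}. These do not depend on $\sigma_1$. Take $\sigma_1$ small and then $\mu$ small. By the last estimate and Lemma \ref{lem:family}, the solution is $(K,\eps)$-trapped from $s_1$ with $\eps\equiv\eps_1$.

As $\mu\to0$, $t(s_1+L)$ has a limit smaller than $1$, and $\lambda(s_1+L)$ has a positive limit. Proposition \ref{prop:outer} therefore provides $t_1<1$ and $X_1\in(0,1)$, independent of $\mu$, such that the solution exists on $[t_1,T]\times[-X_1,X_1]$ minus the point $(T,0)$.

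\textbf{Step 3: The rest of the channel.} For $t'\le1$, the map $\xi+t'g(\xi)$ is a homeomorphism of $[0,2\pi]$ with positive derivative in the interior. By compactness there is $t_3>1$ such that, for $t\le t_3$, $(\bar v,\bar h)$ is bounded and holomorphic in a fixed neighborhood of $[X_1/2,2\pi-X_1/2]$. Let $c_g=1+\max|g|$. Choose $t_2\in(t_1,1)$ with $2-t_2<t_3$ and $4c_g(1-t_2)<X_1$. On $[t_2,2-t_2]$ we use Remark \ref{rk:real} with
\[
x_-=X_1/2+c_g(t-t_2),\qquad x_+=2\pi-x_-,\qquad\eta<\tfrac12\rho_0(1-t_2)^{3/2}.
\]
Condition (H3) follows from \eqref{stage1}. For small $\mu$, Lemma \ref{lem:stab} gives a solution near $[X_1,2\pi-X_1]$ up to time $2-t_2$, and $2-t_2>T$.

The three steps cover $[0,T]\times\T$ minus the point $(T,0)$. By Lemma \ref{lem:SL} they define a single periodic analytic solution of \eqref{PE}. Theorems \ref{th:profile} and \ref{th:cusp} apply to it. In particular $u_X(t,0,0)\to-\infty$ as $t\uparrow T$, so its lifespan is $T$.
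\end{proof}

\section{Breakdown without symmetry}\label{sec:break}

\begin{lemma}\label{lem:kinetic}
Let $(u,w,p)\in C^1([0,t_*]\times\T\times[0,1])$ solve \eqref{PE}. For $q<0$ there is a unique $c=c(t,X,q)<\min_Zu$ such that
\[
\int_0^1\frac{dZ}{u-c}=-\frac1q .
\]
The function $f=\partial_qc$ takes values in $(0,1]$, is nonincreasing in $q$, and satisfies
\begin{equation}\label{kin}
f_t+(cf)_X=0,\qquad f\,|c-q|\le\Bigl(\int_0^1u^2\,dZ\Bigr)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
For $c<\min_Zu$ let $I_j(t,X,c)=\int_0^1(u-c)^{-j}dZ$. Since $u$ is Lipschitz in $Z$, $I_1$ increases from $0$ to $\infty$ as $c$ increases to $\min_Zu$. This defines $c$, and $f=I_1^2/I_2$. Both are $C^1$ in $(t,X)$. By the Cauchy--Schwarz inequality,
\[
f\le1,\qquad\partial_c\log(I_1^2/I_2)=2I_2/I_1-2I_3/I_2\le0 .
\]

For a smooth function $F$, \eqref{PE} implies
\[
\partial_t\int_0^1F(u)\,dZ+\partial_X\int_0^1uF(u)\,dZ+p_X\int_0^1F'(u)\,dZ=0 .
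\]
For $F=1/(u-c)$ with $c$ fixed we have $uF=1+cF$, so $(\partial_t+c\partial_X-p_X\partial_c)I_1=0$. The level sets of $I_1$ therefore satisfy $c_t+cc_X+p_X=0$. Differentiating in $q$ gives the first part of \eqref{kin}.

Finally, $\int_0^1\frac u{u-c}\,dZ=1+cI_1=(c-q)I_1$. Hence
\[
f\,|c-q|\le\frac{I_1}{I_2}\,I_2^{1/2}\Bigl(\int_0^1u^2dZ\Bigr)^{1/2}=f^{1/2}\Bigl(\int_0^1u^2dZ\Bigr)^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:break}]
Choose $\xi_0$ with $1+t_*g'(\xi_0)<0$ and $g(\xi_0)\ne0$. By the symmetry $u\mapsto-u(t,-X,Z)$ we may assume $q_0=g(\xi_0)<0$. Let $X_0=\xi_0+t_*q_0$. The function $q\mapsto g(X_0-qt_*)-q$ vanishes at $q_0$ and has positive derivative there. So there are $q_1<q_2<0$ and an open interval $U\ni X_0$ such that
\begin{equation}\label{fold}
g(X-q_1t_*)<q_1,\qquad g(X-q_2t_*)>q_2\qquad\text{for }X\in U .
\end{equation}

Suppose that there is a sequence of solutions on $[0,t_*]$ with $k^{-1}+\|\tilde u_0\|_{L^\infty}\to0$. The data are uniformly bounded and tend to $0$ for $Z>0$, while $\min_Zu_0\to\min(g,0)$. We compute the limit of $f(0,X,q)$ for $q<0$.
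\begin{itemize}
\item If $q<g(X)$, then $I_j\to(-c)^{-j}$ uniformly for $c$ near $q$. So $c(0,X,q)\to q$ and $f\to1$.
\item If $q>g(X)$, then $\liminf(q-c)\ge q-g(X)>0$. So $f\to0$ by \eqref{kin}.
\end{itemize}

Let $\psi\ge0$ be smooth and supported in $U$, with $\int\psi=1$. The energy $\|u(t)\|_{L^2}$ is conserved. By \eqref{kin},
\[
\Bigl|\frac d{dt}\int_\T f\,\psi(X+q(t_*-t))\,dX\Bigr|=\Bigl|\int_\T f\,(c-q)\,\psi'(X+q(t_*-t))\,dX\Bigr|\le\|u_0\|_{L^2}\|\psi'\|_{L^2}\to0 .
\]
Dominated convergence at $t=0$ and \eqref{fold} now give
\[
\int_\T f(t_*,X,q_1)\psi\,dX\to0,\qquad\int_\T f(t_*,X,q_2)\psi\,dX\to1 .
\]
This is impossible, because $q_1<q_2$ and $f$ is nonincreasing in $q$.
\end{proof}

\end{document}
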